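# The topological expansion of the HCIZ integral at every real coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The all-order large-$N$ expansion of the Harish-Chandra–Itzykson–Zuber (HCIZ) integral was known only at small coupling. We prove it at every real coupling, for the free energy and all correlators, for a large class of spectra. The class includes all pairs of positive one-cut densities with square-root or hard edges. The coefficients are the analytic continuations of the monotone Hurwitz generating functions. We also determine exactly which Hölder classes of spectra exclude a phase transition. The main tool is a new Lee–Yang theorem for the integral.

## 1. Introduction

Let $A,B$ be diagonal $N\times N$ matrices with empirical spectral measures $\mu_N,\nu_N$. Put $Y=UBU^*$ and

$$Z_N(t)=\int_{U(N)}e^{tN\operatorname{Tr}AY}\,dU .$$

The basic asymptotic problem for this integral [HC, IZ, Ma] is to prove the topological expansion

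$$\log Z_N(t)\sim\sum_{g\ge0}N^{2-2g}F_g(t;\mu_N,\nu_N).\tag{1}$$

The coefficients are known as power series in $t$ [Co, GGN]:

$$F_g(t;\mu,\nu)=\sum_{d\ge1}\frac{t^d}{d!}\sum_{\lambda,\lambda'\vdash d}(-1)^{\operatorname{len}\lambda+\operatorname{len}\lambda'}\,\vec H_g(\lambda,\lambda')\prod_i\int x^{\lambda_i}d\mu\,\prod_j\int y^{\lambda'_j}d\nu .\tag{2}$$

Here $\vec H_g$ are the monotone double Hurwitz numbers. In general these series have a finite radius of convergence.

### Previous results

*All real $t$, leading order.* Guionnet and Zeitouni [GZ] proved Matytsin's prediction [Ma]. If $A,B$ are Hermitian and uniformly bounded, and $\mu_N\to\mu$, $\nu_N\to\nu$ weakly, then $N^{-2}\log Z_N(t)$ has a limit $F(t;\mu,\nu)$. Belinschi, Guionnet and Huang [BGH] studied its first derivatives. Maillard and Mourrat [MM] give a numerical scheme for $F$ and list the few exactly solvable cases.

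*Small $t$, all orders.* Building on [CGM], Guionnet and Novak [GN] proved (1) for small real $t$. They describe this as the perturbative version of an expansion conjectured by Matytsin. Buc-d'Alché [Bu] made the range of $t$ independent of the order. Novak [N1, N2] obtained (1) for small complex $t$ and complex matrices. In [N3] he proved an averaged analogue, again at small coupling.

To our knowledge, apart from exactly solvable and low-rank cases, no correction to the leading order had been established at large coupling. Nor was it known when $F$ is analytic in $t$.

### Results

Let $\mathbf w=(w_1,\dots,w_\ell)$ be nonempty words in $A$ and $Y$. Let $\kappa^t$ denote joint cumulants under the possibly complex measure $Z_N(t)^{-1}e^{tN\operatorname{Tr}AY}dU$. Set

$$W_N(t)=N^{\ell-2}\kappa^t(\operatorname{Tr}w_1,\dots,\operatorname{Tr}w_\ell)\quad(\ell\ge1),\qquad W_N(t)=N^{-2}\log Z_N(t)\quad(\ell=0).$$

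Each Taylor coefficient of $W_N$ at $0$ is, for large $N$, a series in $N^{-2}$ whose coefficients are universal polynomials in the moments of $\mu_N,\nu_N$ (Lemma 5). Collecting the coefficients of $N^{-2g}$ defines a formal series $F_g^{\mathbf w}(t;\mu_N,\nu_N)$. For $\ell=0$ this is (2).

For a compactly supported probability measure $\mu$ on $\mathbb R$ with quantile function $q_\mu:(0,1)\to\mathbb R$, put

$$\omega_\mu(h)=\sup_{|u-v|\le h}|q_\mu(u)-q_\mu(v)|.$$

Write $A_N\to\mu$ if the support of $\mu$ is an interval, $\mu_N\to\mu$ weakly, and the extreme eigenvalues of $A_N$ tend to the endpoints of the interval. In this case $q_{\mu_N}\to q_\mu$ uniformly, because these functions are monotone and $q_\mu$ is continuous.

**Theorem A.** *Let $A_N,B_N$ be Hermitian with uniformly bounded norms. Assume one of the following.*

*(i) $A_N\to\mu$, $B_N\to\nu$, and $\liminf_{h\to0}\omega_\mu(h)\omega_\nu(h)/h=0$.*

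*(ii) $B_N\to\nu$ and $\omega_\nu(h)=O(h)$, with no further assumption on $A_N$.*

*Then for every $T>0$ there are a convex complex neighbourhood $\mathcal O$ of $[-T,T]$ and an $N_0$ such that the following hold for $N\ge N_0$.*

1. *$Z_N$ has no zeros in $\mathcal O$.*
2. *Each $F_g^{\mathbf w}(\cdot\,;\mu_N,\nu_N)$ converges near $0$ and extends holomorphically to $\mathcal O$, where it is bounded uniformly in $N$.*
3. *For every $\mathbf w$ and every $G\ge1$,*
$$\sup_{t\in\mathcal O}\Big|W_N(t)-\sum_{g<G}N^{-2g}F_g^{\mathbf w}(t;\mu_N,\nu_N)\Big|=O(N^{-2G}).$$

*If $\mu_N\to\mu$ weakly, the coefficients converge on $\mathcal O$ to the analytic continuations of $F_g^{\mathbf w}(\cdot\,;\mu,\nu)$.*

No smoothness and no rate of convergence is assumed. Condition (ii) says that $\nu$ dominates a multiple of Lebesgue measure on its support.

Condition (i) holds whenever both measures have densities $\rho$ with $1/\rho$ integrable on the support. Indeed, if $(x,y)$ has mass at most $h$, Cauchy–Schwarz gives $(y-x)^2\le h\int_x^y1/\rho$, so $\omega(h)=o(\sqrt h)$. This covers the semicircle law, the atomless Marchenko–Pastur laws and all regular one-cut equilibrium measures.

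The hypotheses are sharp on the Hölder scale.

**Theorem B.** *Let $0\le\alpha,\beta\le1$. The limit $F(\cdot\,;\mu,\nu)$ is real-analytic on $\mathbb R$ for all compactly supported $\mu,\nu$ with $\omega_\mu(h)=O(h^\alpha)$ and $\omega_\nu(h)=O(h^\beta)$ if and only if*

$$\alpha+\beta>1\qquad\text{or}\qquad\max(\alpha,\beta)=1 .$$

The key input is a zero-free region at finite size. For $a,b\in\mathbb C^n$ let

$$\mathcal I(a,b)=\int_{U(n)}\exp\operatorname{Tr}\big(\operatorname{diag}(a)\,U\operatorname{diag}(b)\,U^*\big)\,dU .$$

For $k,r>0$, call $a$ a **$(k,r)$-chain** if its entries can be split into blocks with two properties:

- each block has at least $k$ entries;
- the $j$th block lies within distance $r$ of a real centre $c_j$, where $|c_{j+1}-c_j|\le r$.

**Theorem C.** *If $a$ is a $(k,r)$-chain, $b$ is a $(k,r')$-chain and $rr'\le k/3200$, then $\mathcal I(a,b)\ne0$.*

The number of blocks is unrestricted, so the coupling need only be small at the scale of one block.

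**Corollary D.** *In the setting of Theorem A, let $\mu_N\to\mu$ weakly and fix $t>0$.*

1. *Under $Z_N(t)^{-1}e^{tN\operatorname{Tr}AY}dU$, the centred traces of self-adjoint polynomials in $A,Y$ converge jointly to Gaussian variables.*
2. *Let $x_1,\dots,x_N$ be nonintersecting Brownian bridges on $[0,1]$, with variance parameter $1/(tN)$, from the spectrum of $A_N$ to that of $B_N$. For real polynomials $f$ and times $s$, the centred sums $\sum_if(x_i(s))$ converge jointly to Gaussian variables.*

For comparison, Huang [Hu] proved rigidity and edge universality for these bridges, assuming that the limit shape extends past the terminal time.

**Sources of the method.** Lemma 1 combines the argument principle with Descartes' rule, in the tradition of Pólya, Obreschkoff and Schoenberg [Sc]. Section 3 uses Bernstein's argument for separately analytic functions (see [JP]). Nonvanishing appears as a hypothesis for convergence in [GGN, §4]. Section 5 combines conformal re-expansion, in the spirit of [Ba], with the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [CGTV]. We do not use the small-coupling theorems above.

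## 2. A zero-free strip

The function $\mathcal I$ is entire, is symmetric in the entries of each argument, and satisfies $\mathcal I(a,b)=\mathcal I(b,a)$. It is therefore an entire function $\mathcal I(P,Q)$ of the coefficients of the monic polynomials with roots $a$ and $b$. With $\Delta$ the Vandermonde product, the HCIZ formula reads

$$\mathcal I(a,b)=\Big(\prod_{j<n}j!\Big)\frac{\det[e^{a_ib_j}]}{\Delta(a)\Delta(b)}.\tag{3}$$

**Lemma 1.** *Let $b_1\le\dots\le b_n$ be real, with $b_{j+1}-b_j\le\delta$. If all $a_i$ lie in an open horizontal strip $S$ of height $\pi/\delta$, then $\mathcal I(a,b)\ne0$.*

*Proof.* By Hurwitz's theorem on $S^n$, we may assume that the gaps $\delta_j=b_{j+1}-b_j$ are positive. By (3) and its confluent form, it suffices to show that a nonzero sum $f(x)=\sum_jc_je^{b_jx}$ has at most $n-1$ zeros in $S$, counted with multiplicity.

Suppose it has at least $n$. After a small perturbation, all $c_j$ are nonzero. Choose zero-free lines $\operatorname{Im}x=y_0$ and $\operatorname{Im}x=y_1$ in $S$ that enclose $K\ge n$ zeros. Put $H=y_1-y_0\in(0,\pi/\delta)$.

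Let $V(y)$ be the increment of $\arg f$ along the line $\operatorname{Im}x=y$. The extreme terms of $f$ dominate as $\operatorname{Re}x\to\pm\infty$, so the argument principle gives

$$2\pi K=V(y_0)-V(y_1)+H\sum_{j<n}\delta_j .$$

Put $\theta_j(y)=\arg(c_{j+1}/c_j)+y\delta_j$, and let $\|\theta\|$ be the distance from $\theta$ to $2\pi\mathbb Z$. We claim that

$$|V(y)|\le\sum_{j<n}\|\theta_j(y)\|.$$

For $\varphi\in[0,\pi)$, let $m(\varphi)$ count the real zeros of the real exponential sum $\xi\mapsto\operatorname{Im}\big(e^{-\mathrm i\varphi}f(\xi+\mathrm iy)\big)$. The intermediate value theorem gives $|V(y)|\le\int_0^\pi m(\varphi)\,d\varphi$. By Descartes' rule, for almost every $\varphi$ the number $m(\varphi)$ is at most the number of sign changes in the sequence $\operatorname{Im}(e^{-\mathrm i\varphi}c_je^{\mathrm iyb_j})$. Terms $j$ and $j+1$ have opposite signs on a set of $\varphi$ of measure $\|\theta_j(y)\|$. This proves the claim.

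Hence

$$2\pi K\le\sum_{j<n}\big(\|\theta_j(y_0)\|+\|\theta_j(y_1)\|+H\delta_j\big).$$

Since $H\delta_j\le\pi$, the $j$th summand is the sum of the pairwise distances between the three points $0,\theta_j(y_0),\theta_j(y_1)$ of $\mathbb R/2\pi\mathbb Z$. Such a sum is at most $2\pi$. Thus $K\le n-1$, a contradiction. ∎

## 3. Proof of Theorem C

Lemma 1 requires real points with small individual gaps. To remove this requirement, we place each chain in a holomorphic family whose real members have small gaps. Write $\langle z\rangle=\sqrt{1+|z|^2}$.

**Lemma 2.** *Let $a$ be a $(k,r)$-chain. There are monic polynomials $P_z$ of degree $n$, with coefficients polynomial in $z\in\mathbb C$, such that:*

*(a) the roots of $P_{\mathrm i}$ are the entries of $a$;*

*(b) every root of $P_z$ is within $9\langle z\rangle r$ of one of the centres;*

*(c) for real $z$, all roots are real, and consecutive roots differ by at most $16\pi\langle z\rangle r/k$.*

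*Proof.* First take a single block $u_1,\dots,u_m$ in the closed unit disc. Put

$$v_i=\operatorname{Re}u_i+z\operatorname{Im}u_i,\qquad f(w)=\prod_i(w-v_i),\qquad s=9(1+z^2),\qquad \Lambda=\langle z\rangle .$$

Then $|v_i|\le\Lambda$ and $|s|\le9\Lambda^2$. Define $p_z$ by

$$p_z(w+s/w)=f(w)+f(s/w)-f(0).$$

For $j\ge1$, the expression $w^j+(s/w)^j$ is a monic polynomial of degree $j$ in $w+s/w$, with coefficients polynomial in $s$. So $p_z$ is well defined, monic and polynomial in $z$. At $z=\mathrm i$ we have $s=0$ and $p_{\mathrm i}(x)=\prod_i(x-u_i)$.

Suppose $|x|>9\Lambda$. Write $x=w+s/w$ with $|s/w|\le3\Lambda$, so that $|w|>6\Lambda$. Then

$$|f(w)|>(5\Lambda)^m\ge(4\Lambda)^m+\Lambda^m\ge|f(s/w)|+|f(0)|,$$

and $p_z(x)\ne0$.

Now let $z$ be real and put $w=3\Lambda e^{\mathrm i\theta}$. Then

$$p_z(6\Lambda\cos\theta)=2\operatorname{Re}f(w)-f(0),\qquad |f(w)|\ge(2\Lambda)^m>|f(0)| .$$

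As $\theta$ runs over $[0,\pi]$, the argument of $f(w)$ increases from $0$ to $m\pi$. Its derivative is $\sum_i\operatorname{Re}\frac{w}{w-v_i}\ge3m/4$. At the points where the argument equals $0,\pi,\dots,m\pi$, the polynomial $p_z$ alternates in sign. These points divide $[-6\Lambda,6\Lambda]$ into $m$ intervals of length at most $8\pi\Lambda/m$, each containing exactly one root.

For a general chain, apply this construction to each block in the variable $(x-c_j)/r$, and multiply the resulting monic polynomials in $x$. Parts (a) and (b) follow. For (c), the union of the intervals $[c_j-6\Lambda r,c_j+6\Lambda r]$ is an interval containing all the roots, and each of its points is within $8\pi\Lambda r/k$ of a root. ∎

*Proof of Theorem C.* Let $P_z$ and $Q_z$ be the families attached to $a$ and $b$. Consider the entire function

$$\Phi(\theta,\theta')=\mathcal I(P_{\cos\theta},Q_{\cos\theta'}),$$

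which is $2\pi$-periodic in each variable. If $|\operatorname{Im}\theta|\le\log6$, then $|\cos\theta|\le37/12$, so $\langle\cos\theta\rangle<\sqrt{11}$.

Let $\theta'$ be real and $|\operatorname{Im}\theta|\le\log6$. The roots of $P_{\cos\theta}$ lie in a strip of height $18\sqrt{11}\,r$. Those of $Q_{\cos\theta'}$ are real, with gaps at most $16\pi\sqrt{11}\,r'/k$. The product of these two numbers is $3168\pi rr'/k<\pi$. So $\Phi\ne0$ by Lemma 1. The same holds with $\theta$ and $\theta'$ exchanged.

Let $\gamma_{jl}$ be the Fourier coefficients of $1/\Phi$ on the real torus. We may shift the contour in either one of the two variables. This gives

$$|\gamma_{jl}|\le C\,6^{-\max(|j|,|l|)}\le C\,6^{-(|j|+|l|)/2}.$$

The Fourier series therefore defines a holomorphic function on $|\operatorname{Im}\theta|,|\operatorname{Im}\theta'|<\frac12\log6$. Its product with $\Phi$ is $1$ by the identity theorem, so $\Phi$ has no zeros there.

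Finally, $\cos\theta_*=\mathrm i$ for $\theta_*=\pi/2-\mathrm i\log(1+\sqrt2)$, and $1+\sqrt2<\sqrt6$. Hence $\mathcal I(a,b)=\Phi(\theta_*,\theta_*)\ne0$. ∎

Case (ii) of Theorem A needs an asymmetric variant.

**Lemma 3.** *Given $L,R\ge1$, there is $r_0\in(0,1]$ with the following property for all $n$. Let $b\in\mathbb C^n$ be a $(k,r)$-chain with $r\le r_0$ and $r/k\le L/n$. If $\|b\|_\infty,\|x\|_\infty\le R$ and $|\operatorname{Im}x_i|\le1/(200L)$ for all $i$, then $\mathcal I(nx,b)\ne0$.*

*Proof.* Let $\mathcal V$ be the open $1/(200LR)$-neighbourhood of $[0,1]$. Let $\psi$ be a conformal map from the unit disc $\mathbb D$ onto $\mathcal V$, with $\psi(0)=0$. Choose $\tau\in(0,1)$ such that

$$|\psi(\zeta)|\le\frac1{3200R(R+10)}\qquad\text{for }|\zeta|\le\tau .$$

Choose $H\ge1$ with $\tau^{1/H}>|\psi^{-1}(1)|$, and put $r_0=1/(1+\cosh H)$. Let $Q_z$ be the family attached to $b$, and set

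$$\Phi(\zeta,\theta)=\mathcal I\big(n\psi(\zeta)x,\,Q_{\cos\theta}\big).$$

For real $\theta$, the roots of $Q_{\cos\theta}$ are real with gaps at most $23\pi L/n$. For $s\in\overline{\mathcal V}$, the points $nsx_i$ lie in a strip of height $n/(50L)$. By Lemma 1 and compactness, $1/\Phi$ is bounded on $\mathbb D\times\mathbb R$.

For $|\operatorname{Im}\theta|\le H$, the roots of $Q_{\cos\theta}$ have modulus at most $R+10$. Theorem C with a single block shows that $\Phi\ne0$ when $|\zeta|\le\tau$ and $|\operatorname{Im}\theta|\le H$.

The coefficient of $\zeta^je^{\mathrm il\theta}$ in $1/\Phi$ therefore has modulus at most

$$C\min(1,\tau^{-j}e^{-H|l|})\le C\tau^{-j/H}e^{-|l|}.$$

As before, $\Phi$ has no zeros in $|\zeta|<\tau^{1/H}$, $|\operatorname{Im}\theta|<1$. This region contains $(\psi^{-1}(1),\theta_*)$. ∎

## 4. Changing the dimension at fixed moments

We will compare integrals of different sizes whose spectra have the same low moments.

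Let $0<h\le1$. Call a measurable function $q:(0,1)\to\mathbb C$ **$(h,r)$-tame** if $|\operatorname{Im}q|\le r$ and $|q(u)-q(v)|\le r$ whenever $|u-v|\le h$.

**Lemma 4.** *Let $q$ be $(h,r)$-tame and let $n\ge4/h$. There is an $(nh/4,4r)$-chain $a\in\mathbb C^n$ with $\|a\|_\infty\le\sup|q|+3r$ and*

$$\frac1n\sum_ia_i^j=\int_0^1q(u)^j\,du\qquad(1\le j\le nh/4).$$

*If $q(u)=a'_{\lceil nu\rceil}$ for some $a'\in\mathbb C^n$, one can take $a=a'$.*

*Proof.* Let $\sigma$ be a positive measure of integer mass $m\ge1$ on the closed unit disc. For $|w|<1$ put

$$E(w)=\exp\int\log(1-xw)\,d\sigma(x),\qquad\text{so that}\qquad(1-|w|)^m\le|E(w)|\le2^m .$$

Write the Taylor polynomial of $E$ of order $m$ as $E_m(w)=\prod_{i=1}^m(1-u_iw)$. For $|w|\le1/3$, Cauchy's estimate gives

$$|E-E_m|\le\tfrac12(2/3)^m<|E|.$$

So $E_m$ has no zeros there, and $|u_i|<3$. Also $\log E_m=\log E+O(w^{m+1})$, so $\sum_iu_i^j=\int x^jd\sigma$ for $j\le m$.

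Now split $(0,1)$ into consecutive intervals of lengths $m_j/n$, with integers $m_j\in[nh/4,nh]$. Let $z_j$ be the value of $q$ at the midpoint of the $j$th interval. Push forward $n$ times Lebesgue measure on this interval by $(q-z_j)/r$, and apply the construction above. The points $z_j+ru_i$ form the $j$th block, with centre $\operatorname{Re}z_j$.

For the last assertion, use the same intervals and centres with the original entries. ∎

The next lemma is standard Weingarten calculus [Co, GGN, Bu]. We include the derivation to record the degree bound. Put

$$D_L(\hbar)=\prod_{c=1}^{L-1}(1-c^2\hbar^2)^L .$$

**Lemma 5.** *Let $\ell\ge1$, and let $w_1,\dots,w_\ell$ have total length at most $L$. For all $n\ge L$ and all complex diagonal $A,B$ of size $n$,*

$$n^{\ell-2}\kappa^0(\operatorname{Tr}w_1,\dots,\operatorname{Tr}w_\ell)=\frac{p(1/n)}{D_L(1/n)} .$$

*Here $p$ is an even polynomial of degree at most $2L^2$. Its coefficients are polynomials, independent of $n$, in $n^{-1}\operatorname{Tr}A^j$ and $n^{-1}\operatorname{Tr}B^j$ for $j\le L$.*

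*Proof.* Words without $Y$ have deterministic traces, and then the claim is immediate. Otherwise write $\prod_i\operatorname{Tr}w_i=\operatorname{Tr}_\gamma(A^{e_1}Y,\dots,A^{e_m}Y)$. Here $\gamma\in S_m$ has $\ell$ cycles, and $\operatorname{Tr}_\gamma$ is the product of the traces along these cycles.

We use Weingarten's formula and the identity $\mathrm{Wg}=\prod_{i\le m}(n+J_i)^{-1}$, where $J_i$ are the Jucys–Murphy elements [MN]. They express the expectation as

$$\sum_{\pi\sigma\tau_1\cdots\tau_s=\gamma}(-1)^sn^{-m-s}\operatorname{Tr}_\pi(A^{e_1},\dots,A^{e_m})\operatorname{Tr}_\sigma(B,\dots,B).$$

The sum is over $\pi,\sigma\in S_m$ and sequences of transpositions $\tau_i$ whose larger entries weakly increase.

Such a sequence is determined by its restrictions to the orbits of the group generated by $\pi,\sigma,\tau_1,\dots,\tau_s$. The sum thus factors over orbits, and the cumulant is the sum of the transitive terms. For these terms the Riemann–Hurwitz formula gives

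$$\#\pi+\#\sigma+\ell-m-s=2-2g,\qquad g\in\mathbb Z_{\ge0},$$

where $\#$ counts cycles. Hence $n^{\ell-2}\kappa^0$ is a power series in $n^{-2}$ when the normalized traces are held fixed. Taking every word equal to $AY$ gives (2).

Each $J_i$ is diagonalizable with integer eigenvalues in $(-L,L)$. So $n^{\ell-2}\kappa^0$ is a rational function of $n$ whose denominator divides $n\prod_{|c|<L}(n+c)^L$. This polynomial has degree at most $2L^2$. The rational function is even and bounded at infinity, which gives the stated form. ∎

## 5. From zero-freeness to the full expansion

Fix $T,M,\varepsilon>0$ and $0<\eta\le1$.

A pair $(a,b)\in\mathbb C^n\times\mathbb C^n$ is **good** if $\|a\|_\infty,\|b\|_\infty\le M$ and

$$\mathcal I(nx,b)\ne0\quad\text{whenever }\|x-ta\|_\infty\le\varepsilon\text{ for some }t\in[-T,T].$$

A pair of compactly supported probability measures $(\mu,\nu)$ is **admissible** if, for every $n\ge1/\eta$, there is a good pair of size $n$ whose empirical measures have the same moments $\int z^j$ as $\mu,\nu$ for all $j\le\eta n$.

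Let $\Omega$ be the open $\varepsilon/(4M)$-neighbourhood of $[-T,T]$ in $\mathbb C$.

**Proposition 6.** *Let $(a,b)$ be a good pair of size $N$ whose empirical measures $(\mu,\nu)$ are admissible. Then each $F_g^{\mathbf w}(\cdot\,;\mu,\nu)$ converges near $0$ and extends holomorphically to $\Omega$. On each compact set $K\subset\Omega$,*

$$|F_g^{\mathbf w}|\le C_g,\qquad\Big|W_N-\sum_{g<G}N^{-2g}F_g^{\mathbf w}\Big|\le C_GN^{-2G}.$$

*The constants depend only on their index and on $T,M,\varepsilon,\eta,\mathbf w,K$.*

*Proof.* **Step 1: a polynomial bound.** We show that there is an integer $e\ge1$, depending only on $\mathbf w$, such that every good pair of any size $n$ satisfies

$$\sup_\Omega|W_n|\le Cn^e.\tag{4}$$

Let $A,B$ be the diagonal matrices of such a pair. The function $\mathcal J(X)=\int e^{\operatorname{Tr}XY}dU$ is holomorphic and invariant under conjugation by $U(n)$, hence also by $GL_n(\mathbb C)$. So it equals $\mathcal I(\cdot,b)$ evaluated at the eigenvalues of $X$.

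Let $\Omega'$ be the $\varepsilon/(2M)$-neighbourhood of $[-T,T]$. Take $t\in\Omega'$ and a matrix $E$ with $\|E\|<\varepsilon/4$. As $v$ runs over $[0,1]$, the eigenvalues of $ntA+vE$ move continuously within the union of the $n$ discs of radius $\|E\|$ about the points $nta_i$. Each therefore moves by at most $2n\|E\|\le n\varepsilon/2$. Goodness now gives $\mathcal J(ntA+E)\ne0$.

The holomorphic function $\log\mathcal J(ntA+E)$ vanishes at $(t,E)=(0,0)$ and has real part at most $Cn^2$. Apply the Borel–Carathéodory inequality first in $t$, through a conformal map, and then on complex lines in $E$. It shows that this function is $O(n^2)$ for $t\in\Omega$ and $\|E\|\le\varepsilon/8$.

By Cauchy's estimate, its derivatives of any fixed order in the entries of $E$, at $E=0$, are also $O(n^2)$. These derivatives are the cumulants $\kappa^t$ of the entries of $Y$. Expanding the traces in matrix entries proves (4).

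**Step 2: conformal coefficients.** Fix a conformal map $\phi$ from $\mathbb D$ onto $\Omega$ with $\phi(0)=0$. For a good pair of size $n$, write

$$W_n(\phi(\zeta))=\sum_{d\ge0}W_{n,d}\,\zeta^d .$$

By (4), $|W_{n,d}|\le Cn^e$ uniformly in $d$.

The number $W_{n,d}$ is a linear combination, with coefficients depending only on $\phi$, of the derivatives

$$W_n^{(j)}(0)=n^{\ell+j-2}\kappa^0(\operatorname{Tr}w_1,\dots,\operatorname{Tr}w_\ell,\underbrace{\operatorname{Tr}AY,\dots,\operatorname{Tr}AY}_{j}),\qquad j\le d .$$

For $\ell=j=0$ the value is $0$.

Let $L=L_0+2d$, where $L_0\ge1$ bounds the total length of $\mathbf w$. Inserting the moments of $\mu,\nu$ in Lemma 5 gives an even rational function

$$R_d=p_d/D_L,\qquad\deg p_d\le2L^2 .$$

It satisfies $W_{n,d}=R_d(1/n)$ whenever $n\ge L$ and the pair has the same first $L$ moments as $\mu,\nu$. By construction, as formal series,

$$F_g^{\mathbf w}(\phi(\zeta);\mu,\nu)=\sum_{d\ge0}\frac{R_d^{(2g)}(0)}{(2g)!}\,\zeta^d.\tag{5}$$

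**Step 3: Markov's inequality.** Put

$$J=2L^2+e,\qquad n_d=\lceil2J^2/\eta\rceil,\qquad u(\hbar)=\hbar^ep_d(\hbar).$$

Then $\deg u\le J$ and $n_d\le C(d+1)^4$. For every $n\ge n_d$, admissibility supplies a good pair of size $n$ with the required $L$ moments. Since $0<D_L(1/n)\le1$, we get $|u(1/n)|\le C$ for all $n\ge n_d$.

Let $S$ be the maximum of $|u|$ on $I=[0,1/n_d]$. Markov's inequality gives $|u'|\le2J^2n_dS$ on $I$. Every point of $I$ is within $1/(2n_d^2)$ of some $1/n$ with $n\ge n_d$. Therefore

$$S\le C+J^2S/n_d\le C+S/2 .$$

So $S\le2C$. Iterating Markov's inequality gives $|u^{(j)}|\le2C(2J^2n_d)^j$ on $I$.

Taylor's formula gives

$$p_d(\hbar)=\frac1{(e-1)!}\int_0^1(1-v)^{e-1}u^{(e)}(v\hbar)\,dv,$$

so $|p_d^{(j)}|\le\max_I|u^{(j+e)}|$ on $I$. For complex $|\hbar|\le2/n_d$ we have $|D_L|\ge1-4L^4/n_d^2\ge1/2$. Hence $|(1/D_L)^{(j)}|\le2\,j!\,n_d^j$ on $I$. By the Leibniz rule,

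$$\max_{[0,1/n_d]}|R_d^{(j)}|\le C_j(d+1)^{C_j}.\tag{6}$$

**Step 4: summation.** By (6), the series (5) converges on $\mathbb D$, with uniform bounds on compact subsets. This proves the assertions about $F_g^{\mathbf w}$.

Let $|\zeta|\le\varrho<1$. If $n_d\le N$, then $W_{N,d}=R_d(1/N)$. Evenness, Taylor's theorem and (6) give

$$\Big|W_{N,d}-\sum_{g<G}\frac{R_d^{(2g)}(0)}{(2g)!}N^{-2g}\Big|\le C(d+1)^CN^{-2G}.$$

Multiplied by $\varrho^d$, these errors sum to $O(N^{-2G})$.

If $n_d>N$, then $d+1\ge cN^{1/4}$. By Step 2 and (6), these terms contribute at most

$$\sum_{d+1\ge cN^{1/4}}C\big(N^e+(d+1)^C\big)\varrho^d,$$

which is also $O(N^{-2G})$. ∎

## 6. Proofs of Theorem A and Corollary D

Fix $T$, and let $M_0\ge1$ bound the norms of $A_N$ and $B_N$. In each case we find $M,\varepsilon,\eta$, independent of $N$, such that Proposition 6 applies for all large $N$.

**Case (i).** Choose $h\in(0,1]$, $r>\omega_\mu(h)$ and $r'>\omega_\nu(h)$ with

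$$Trr'\le10^{-6}h.\tag{7}$$

For large $N$, the quantile functions of $\mu_N$ and $\nu_N$ are $(h,r)$-tame and $(h,r')$-tame respectively. Put

$$\eta=h/4,\qquad\varepsilon=Tr,\qquad M=M_0+3\max(r,r').$$

Let $a$ be an $(\eta n,4r)$-chain and $b$ an $(\eta n,4r')$-chain, both bounded by $M$. If $\|x-ta\|_\infty\le\varepsilon$ with $t\in[-T,T]$, then $nx$ is an $(\eta n,5nTr)$-chain. By (7), $20nTrr'\le\eta n/3200$. So $(a,b)$ is good by Theorem C.

By Lemma 4, the spectra of $A_N,B_N$ therefore form a good pair, and $(\mu_N,\nu_N)$ is admissible.

**Case (ii).** Let $\omega_\nu(h)\le Lh$ for all $h$, with $L\ge1$. Put

$$M=M_0+4,\qquad\varepsilon=\frac1{400\cdot32L},\qquad R=(T+1)M+1,\qquad r=\min\Big(1,\frac{\varepsilon}{4T}\Big).$$

Let $r_0$ be given by Lemma 3 with parameters $32L$ and $R$.

Fix an ellipse that surrounds $[-M_0,M_0]$ and stays within distance $r$ of it. Sweep $\mu_N$ onto this ellipse, that is, average the harmonic measure of its interior against $\mu_N$. This preserves every moment $\int z^j$.

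The Poisson kernel is bounded below for poles in $[-M_0,M_0]$. So the swept measure has an arclength density bounded below independently of $N$. Parametrizing the ellipse by cumulative mass represents this measure as the law of a Lipschitz function $q_N:(0,1)\to\mathbb C$, with Lipschitz constant independent of $N$.

Choose $h$ so small that every $q_N$ is $(h,r)$-tame and $8Lh\le r_0$. Put $\eta=h/4$. For large $N$, the function $q_{\nu_N}$ is $(h,2Lh)$-tame.

For every $n\ge1/\eta$, Lemma 4 now gives a pair $(a,b)$, bounded by $M$, with the required moments. It satisfies $|\operatorname{Im}a_i|\le4r$, and $b$ is an $(\eta n,8Lh)$-chain. The original spectra have the same properties with $n=N$.

For such a pair, $8Lh/(\eta n)=32L/n$. If $\|x-ta\|_\infty\le\varepsilon$ with $t\in[-T,T]$, then $\|x\|_\infty\le R$ and $|\operatorname{Im}x_i|\le2\varepsilon$. So all these pairs are good by Lemma 3.

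**Conclusion.** In both cases, apply Proposition 6 and let $\mathcal O$ be the $\varepsilon/(8M)$-neighbourhood of $[-T,T]$. If $\mu_N\to\mu$, the Taylor coefficients of $F_g^{\mathbf w}(\cdot\,;\mu_N,\nu_N)$ converge, since they are polynomials in the moments. Montel's theorem gives the last assertion of Theorem A. ∎

**Remark.** The proof of case (i) uses only tameness and (7). It therefore gives a uniform expansion for all bounded complex spectra with these two properties. Taking $h=1$ and absorbing the phase of $t$ into $A$ recovers Novak's expansion of the HCIZ integral at small complex coupling [N1, N2].

*Proof of Corollary D.* By Theorem A, each $\ell$th cumulant of traces is $N^{2-\ell}(c+o(1))$. So the covariances converge and the higher cumulants tend to zero. This proves part 1.

For part 2, condition Hermitian Brownian motion started at $A$ on its spectrum at time $1$. This gives the standard representation of the bridges as the eigenvalues of

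$$X(s)=(1-s)A+sY+(tN)^{-1/2}\,\Gamma^\circ(s).\tag{8}$$

Here $U$ has the tilted law, and $\Gamma^\circ$ is an independent standard Hermitian Brownian bridge.

By Wick's formula, conditionally on $U$, an $l$th cumulant of traces of polynomials in the $X(s)$ is $N^{2-l}$ times a polynomial in $N^{-2}$ and normalized traces of words in $A,Y$. A $p$th cumulant of such normalized traces is $N^{2-2p}(c+o(1))$. By the Leonov–Shiryaev formula for cumulants of products, the same holds for polynomials in them.

In the law of total cumulance for an $\ell$th cumulant, a partition with $p$ blocks thus contributes $N^{2p-\ell}N^{2-2p}(c+o(1))=N^{2-\ell}(c+o(1))$. We conclude as in part 1. ∎

## 7. Proof of Theorem B

Take matrices whose eigenvalues are quantiles of $\mu$ and $\nu$. If $\alpha+\beta>1$, case (i) of Theorem A applies. If $\max(\alpha,\beta)=1$, case (ii) applies, after exchanging $A$ and $B$ if necessary. In both cases $F$ is the analytic continuation of $F_0$ along $\mathbb R$.

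Otherwise we may increase the exponents so that $\alpha+\beta=1$ and $0<\alpha,\beta<1$. Let $\mu_+$ and $\nu_+$ be the laws of $u^\alpha$ and $u^\beta$, for $u$ uniform on $(0,1)$. Let $\mu,\nu$ be their symmetrizations about $0$. Both pairs lie in the prescribed Hölder classes. We show that at least one of them has a non-analytic limit $F$.

Let $N=2n$, $a_i=(i/n)^\alpha$ and $b_i=(i/n)^\beta$ for $i\le n$. Consider Brownian bridges from $a_i$ to $b_i$, with variance parameter $1/(tN)$, conditioned not to intersect. Let $\pi_n$ be the probability that they all stay positive.

**Claim.** *There is $t_0$ such that $\pi_n\ge1/(2n)$ for all $t\ge t_0$ and all $n$.*

*Proof.* Group the indices into the ranges $2^j\le i<2^{j+1}$. Put

$$x_j=(2^j/n)^\alpha,\qquad y_j=(2^j/n)^\beta,\qquad l_j(s)=(1-s)x_j+sy_j .$$

Since $l_{j+1}\ge2^{\min(\alpha,\beta)}l_j$, we can fix $\epsilon>0$ so that the tubes $|x-l_j(s)|\le2\epsilon l_j(s)$ are disjoint and lie in $x>0$.

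Lower the starting points of group $j$ to distinct points of $[(1-\epsilon)x_j,x_j]$, and its ending points to distinct points of $[(1-\epsilon)y_j,y_j]$. Nonintersecting bridges are stochastically increasing in their endpoints [CH, Lemmas 2.6–2.7], so this can only decrease $\pi_n$.

Now condition only on nonintersection within each group. The groups are then independent. If each group stays in its tube, all paths are positive and disjoint. Further conditioning on disjointness can only raise the probability of this event. So $\pi_n$ is at least the product of the probabilities that the separate groups stay in their tubes.

Let group $j$ have $m\le2^j$ paths. Use the representation (8) with $m\times m$ matrices and the same variance parameter. The group stays in its tube if

$$\|\Gamma^\circ(s)\|\le\epsilon\sqrt{tN}\,l_j(s)\qquad\text{for all }s .$$

Write $\Gamma^\circ(s)=(1-s)\Gamma(s/(1-s))$, with $\Gamma$ a Hermitian Brownian motion. By Brownian scaling, this event has the same probability as

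$$\sup_{u\ge0}\frac{\|\Gamma(u)\|}{1+u}\le\epsilon\sqrt{tNx_jy_j}=\epsilon\sqrt{2t\,2^j}.$$

The standard bound $\mathbb E\|\Gamma(u)\|^2\le Cmu$ and Doob's inequality on dyadic intervals show that the supremum has mean at most $C\sqrt m$. So there is $t_0$, independent of $j$ and $n$, such that the event has probability at least $1/2$ for $t\ge t_0$. There are at most $1+\log_2n$ groups, which proves the claim. ∎

Let $D^+=\det[e^{tNa_ib_j}]_{i,j\le n}$. Let $D$ be the corresponding $N\times N$ determinant for the points $\pm a_i$ and $\pm b_j$, listed in increasing order.

By the Karlin–McGregor formula, $D/(D^+)^2$ is the probability that the conditioned family above and an independent reflected copy do not meet. It lies between $\pi_n^2$ and $1$. Hence, for $t\ge t_0$,

$$N^{-2}\log\big(D/(D^+)^2\big)\longrightarrow0 .$$

On the other hand, by (3) and the identity $\binom{2n}2-2\binom n2=n^2$, the same quantity equals

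$$N^{-2}\log Z_N(t)-\tfrac12n^{-2}\log Z_n^+(2t)+\tfrac14\log t+K_N .$$

Here $Z_N$ and $Z_n^+$ are the integrals for the symmetric and the positive spectra, and $K_N$ does not depend on $t$. Passing to the limit, we find that

$$F(t;\mu,\nu)-\tfrac12F(2t;\mu_+,\nu_+)+\tfrac14\log t$$

is constant on $[t_0,\infty)$.

If both free energies were real-analytic on $(0,\infty)$, this expression would be constant on all of $(0,\infty)$. That is impossible: as $t\downarrow0$, both free energies tend to $0$ while $\log t\to-\infty$. ∎

**Scope.** When both (i) and (ii) fail, for instance when both spectra have gaps, the argument gives the expansion only in the range allowed by (7). We do not describe the asymptotics beyond a phase transition.

## References

- [Ba] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.
- [BGH] S. Belinschi, A. Guionnet, J. Huang, Large deviation principles via spherical integrals, arXiv:2004.07117.
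- [Bu] T. Buc-d'Alché, Topological expansion of unitary integrals and maps, arXiv:2304.12785.
- [CGM] B. Collins, A. Guionnet, E. Maurel-Segala, Asymptotics of unitary and orthogonal matrix integrals, *Adv. Math.* 222 (2009).
- [CGTV] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, A new approach to strong convergence, arXiv:2405.16026.
- [CH] I. Corwin, A. Hammond, Brownian Gibbs property for Airy line ensembles, *Invent. Math.* 195 (2014).
- [Co] B. Collins, Moments and cumulants of polynomial random variables on unitary groups, the Itzykson–Zuber integral, and free probability, *IMRN* (2003).
- [GGN] I. Goulden, M. Guay-Paquet, J. Novak, Monotone Hurwitz numbers and the HCIZ integral, arXiv:1107.1015.
- [GN] A. Guionnet, J. Novak, Asymptotics of unitary multimatrix models: the Schwinger–Dyson lattice and topological recursion, arXiv:1401.2703.
- [GZ] A. Guionnet, O. Zeitouni, Large deviations asymptotics for spherical integrals, *J. Funct. Anal.* 188 (2002); addendum, 216 (2004).
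- [HC] Harish-Chandra, Differential operators on a semisimple Lie algebra, *Amer. J. Math.* 79 (1957).
- [Hu] J. Huang, Edge universality for nonintersecting Brownian bridges, arXiv:2011.01752.
- [IZ] C. Itzykson, J.-B. Zuber, The planar approximation II, *J. Math. Phys.* 21 (1980).
- [JP] M. Jarnicki, P. Pflug, *Separately Analytic Functions*, EMS, 2011.
- [Ma] A. Matytsin, On the large N limit of the Itzykson–Zuber integral, arXiv:hep-th/9306077.
- [MM] A. Maillard, J.-C. Mourrat, Efficient computation of the asymptotics of extensive-rank HCIZ integrals, arXiv:2609.07771.
- [MN] S. Matsumoto, J. Novak, Jucys–Murphy elements and unitary matrix integrals, *IMRN* (2013).
- [N1] J. Novak, On the complex asymptotics of the HCIZ and BGW integrals, arXiv:2006.04304.
- [N2] J. Novak, Topological expansion of oscillatory BGW and HCIZ integrals at strong coupling, arXiv:2203.10746.
- [N3] J. Novak, Quasimodular asymptotics of spherical integrals, arXiv preprint, February 2025.
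- [Sc] I. J. Schoenberg, Extensions of theorems of Descartes and Laguerre to the complex domain, *Duke Math. J.* 2 (1936).
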